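\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\title{Graph distance on the trace of\\three-dimensional simple random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the endpoint distance and the diameter of the trace of an $n$-step simple random walk on $\Z^3$ are $n^{\theta+o(1)}$ almost surely, and that their $p$-th moments are $n^{p\theta+o(1)}$ for every $p>0$. Here $2\theta$ is the percolation dimension of three-dimensional Brownian motion. We also show that joining the endpoints of a Brownian range by steps of size at most $h$ within the range takes $h^{-2\theta+o(1)}$ steps. Thus the Brownian exponent, so far known for exact self-intersections, is unchanged when near-intersections may be used as shortcuts.
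\end{abstract}

\section{Introduction}

We study the length of the shortest path between two sites in the trace of simple random walk on $\Z^3$, a problem that goes back to Burdzy and Lawler~\cite{BL}.

For the endpoints of an $n$-step walk, cut times give a polynomial lower bound~\cite{L96}, and loop erasure bounds the expected distance by $n^{5/6+o(1)}$~\cite{L99}. The Brownian version of the problem was recently treated by Shiraishi~\cite{S}. Let $W$ be standard Brownian motion in $\R^3$ started at $0$. Cut $[0,1]$ into $n$ equal intervals, join two of them when their images under $W$ meet, and let $L_n$ be the distance from the first to the last. By \cite[Theorem 1.1]{S}, there is $\theta\in(1/2,5/6]$ such that $L_n$ and the diameter of this graph are $n^{\theta+o(1)}$ almost surely, with the corresponding growth of all moments. Moreover,
\[
 \gamma:=2\theta
\]
is the least Hausdorff dimension of a curve from $W_0$ to $W_1$ in $W([0,1])$. B\"aumler and Hutchcroft~\cite{BH} independently obtained the exponent in expectation, for a general class of scale invariant models.

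Both papers leave the random walk open. The existence of its exponent and the equality with $\theta$ are asked in \cite[Question 8.1]{S}, and are recorded as open in \cite[Remark 1.3]{HLPS}. The difficulty is that strong approximation does not preserve intersections. The walk can close a loop where the Brownian path only comes near itself, and a shortest path will seek out such places. In dimensions five and higher, Hern\'andez-Torres, Li, Procaccia and Shiraishi~\cite{HLPS} overcome a related difficulty by coupling intersection patterns, using the linear growth of distances there. We instead bound the total effect of all near-intersections on Brownian distances.

Let $S$ be simple random walk on $\Z^3$ with $S_0=0$. For $n\le\infty$, let $\mathcal R_n$ be the graph of sites visited and edges traversed up to time $n$. With $T_R=\min\{n:|S_n|>R\}$, put
\[
 A_n=d_{\mathcal R_n}(0,S_n),\qquad U_n=\operatorname{diam}\mathcal R_n,\qquad
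 D_R=d_{\mathcal R_{T_R}}(0,S_{T_R}).
\]
An \emph{$h$-chain} in a set is a finite sequence of its points in which each step has Euclidean length at most $h$. Let $\ell(h)$ be the least number of steps of an $h$-chain from $W_0$ to $W_1$ in $W([0,1])$.

\subsection{Main result}

The following theorem extends the distance asymptotics of \cite[Theorem 1.1]{S} to the random walk and to chains in the Brownian range.

\begin{theorem}\label{thm:main}
Almost surely,
\begin{equation}\label{eq:as}
 A_n=n^{\theta+o(1)},\qquad U_n=n^{\theta+o(1)},\qquad D_R=R^{\gamma+o(1)}.
\end{equation}
For every $p>0$,
\begin{equation}\label{eq:moments}
 \E A_n^p=n^{p\theta+o(1)},\qquad \E U_n^p=n^{p\theta+o(1)},\qquad
 \E D_R^p=R^{p\gamma+o(1)}.
\end{equation}
Furthermore, almost surely $\ell(h)=h^{-\gamma+o(1)}$ as $h\downarrow0$.
\end{theorem}

\begin{remark}
This answers all three-dimensional parts of \cite[Question 8.1]{S} affirmatively. It also shows that the exponent estimated numerically as $1.48005(9)$ by Shi, Li and Deng~\cite{SLD} exists and is the Brownian percolation dimension.
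\end{remark}

\subsection{Further results}

The same proof covers the infinite trace and permits additional edges of subpolynomial length.

\begin{theorem}\label{thm:further}
\textup{(i)} Almost surely, $d_{\mathcal R_\infty}(0,y)=|y|^{\gamma+o(1)}$ as $|y|\to\infty$ in $\mathcal R_\infty$, and the ball of radius $k$ about $0$ in $\mathcal R_\infty$ has $k^{1/\theta+o(1)}$ vertices.

\textup{(ii)} Let $1\le h_n=n^{o(1)}$. The assertions about $A_n$ and $U_n$ in Theorem~\ref{thm:main} remain true if all vertices of $\mathcal R_n$ at Euclidean distance at most $h_n$ are joined by edges.
\end{theorem}

Both theorems rest on Theorem~\ref{thm:compare}, which compares Brownian distances with and without short jumps, simultaneously for all pairs of endpoints in a ball. It is stated later because it needs more notation.

\subsection{Proof of the main theorem}

The upper bounds follow from the submultiplicative argument of \cite[Section 2]{S}, once we know that macroscopic Brownian intersections are shared by the walk.

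For the lower bounds we work at spatial scale $N$ and allow a path in the Brownian range to make jumps of bounded length, at a toll $N^\delta$ each. We permit jumps at each lattice site independently with probability $p$, and differentiate the expected distance in $p$. Suppose that one jump replaces a detour of cost $G$. Then, in a ball of radius $r$ slightly below $G^{1/\gamma}$, two Brownian segments nearly touch without meeting. Given the path outside the ball, the expected number of such places is polynomially small. On the other hand, with conditional probability bounded below, the path inside the ball supplies a true connection whose use costs about $r^\gamma$. Every shortest path must then pay this amount inside the ball, so the number of such balls is controlled by the distance itself. Hence the derivative is negligible. The bound $r^\gamma$ on the cost of the connection must hold even when jumps are allowed, and it comes from an induction on the scale.

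Comparing pivotal events by local modification is an idea from percolation, due to Aizenman and Grimmett~\cite{AG} and, for distances, to van den Berg and Kesten~\cite{BK}. Our selection of a good radius is in the spirit of the iteration over annuli in Gwynne and Miller~\cite{GM}.

\subsection{Organization}

Section~\ref{sec:prelim} collects preliminary estimates, and Section~\ref{sec:upper} proves the upper bound for the walk. Section~\ref{sec:routes} introduces distances with jumps. Section~\ref{sec:resample} constructs the local modification, which is used in Section~\ref{sec:compare} to prove the comparison theorem. Section~\ref{sec:end} deduces the main results, and Section~\ref{sec:questions} lists what remains open.

\section{Preliminary estimates}\label{sec:prelim}

In this section we state the results taken from \cite{S} and prove estimates on hitting, regularity and near-intersections.

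\subsection{Notation and Brownian input}

We write $B(x,r)$ and $\bar B(x,r)$ for open and closed balls, omitting $x$ when $x=0$, and set $K=W([0,\infty))$. A path segment is identified with its range when no confusion can arise. Events defined by the existence of curves or H\"older functions are analytic, hence measurable after completion. Standard facts on Brownian motion and random walk are used as in \cite{LL,MP}.

Consider the intersection graph of the cells $W([i,i+1])$, $0\le i<n$. Let $Y_n$ be one plus the largest diameter of a subgraph induced by consecutive cells. Besides the asymptotics of $L_n$, we use two results of \cite{S}.
\begin{itemize}
\item[(S1)] \cite[Propositions 2.2 and 2.4]{S} We have $\E Y_n=n^{\theta+o(1)}$ and $\Pp(Y_n\ge t\,\E Y_n)\le Ce^{-ct}$ for all $n\ge1$, $t\ge0$.
\item[(S2)] \cite[Proposition 3.7]{S} Let $0<\alpha<\theta$ and $t>0$. Almost surely there is a globally $\alpha$-H\"older function $u:[0,\infty)\to[0,1]$ with $u(0)=0$ and $u=1$ on $[t,\infty)$, taking equal values at times at which $W$ takes equal values.
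\end{itemize}

Fix $0<\alpha<\theta$. For $s>0$ and $0<a<1/20$, let $\mathcal H(s,a)$ be the event that some continuous $f:K\to[0,1]$ vanishes on $K\cap\bar B(2as)$, equals one on $K\setminus B(s/4)$, and satisfies
\[
 |f(W_t)-f(W_{t'})|\le a^{-1}s^{-2\alpha}|t-t'|^\alpha\qquad(t,t'\ge0).
\]

\begin{lemma}\label{lem:holder}
The probability of $\mathcal H(s,a)$ does not depend on $s$ and increases to one as $a\downarrow0$.
\end{lemma}
\begin{proof}
By scaling we may take $s=1$. Apply (S2) for all rational $t$, and choose $t$ smaller than the exit time of $B(1/4)$. By transience, $\bar u(W_{t'})=u(t')$ defines a continuous function on $K$. It is at most $1/2$ near the origin, so $f=(2\bar u-1)_+$ works for all small $a$.
\end{proof}

\subsection{A hitting estimate}

The next lemma is a version of a standard estimate of Lawler; see \cite{L96}.

\begin{lemma}\label{lem:hit}
Let $X$ be Brownian motion or simple random walk in three dimensions, with any starting point. For each $\lambda>0$ there are $\chi\in(0,1]$ and $C$ with the following property. Let $x\in\R^3$ and $1\le\rho\le\rho'$. If $X$ visits $\bar B(x,\rho)$, let $\Gamma$ be its range from the first visit until it next leaves $B(x,\rho')$. Outside an event of probability at most $C(\rho/\rho')^\lambda$, either there is no visit, or an independent copy $X'$ satisfies
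\[
 \sup_{y\in\bar B(x,\rho)}\Pp_y\bigl(X'\text{ leaves }B(x,\rho')\text{ before hitting }\Gamma\bigr)\le C(\rho/\rho')^\chi .
\]
\end{lemma}
\begin{proof}
Put $s_k=100\rho\,4^k$, and let $n$ be the number of $k\ge0$ with $4s_k\le\rho'$. Let $\Gamma_k$ be the part of $\Gamma$ that begins on first leaving $B(x,2s_k)$ and ends when the displacement reaches $s_k/2$. The capacities of these sets are independent.

A path of duration $bs^2$ stays within $s/2$ of its starting point with probability tending to one as $b\downarrow0$, uniformly in $s\ge100$. Its occupation measure has expected Green energy at most $C(bs^2)^{3/2}$, or $C$ for a walk with $bs^2<1$. The variational formula for capacity therefore gives
$\Pp(\operatorname{cap}\Gamma_k<\eta s_k)\le\psi(\eta)$, where $\psi(\eta)\to0$ as $\eta\downarrow0$.
For small $\eta$, the probability that more than $n/2$ of the $\Gamma_k$ have $\operatorname{cap}\Gamma_k<\eta s_k$ is at most $2^n\psi(\eta)^{n/2}\le4^{-\lambda n}$.

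The Green function of $B(x,4s_k)$ is at least $c/s_k$ on $B(x,3s_k)$. Thus, if $\operatorname{cap}\Gamma_k\ge\eta s_k$, then $X'$ hits $\Gamma_k$ between leaving $B(x,s_k)$ and leaving $B(x,4s_k)$ with conditional probability at least $c\eta$. It misses all these sets with probability at most $(1-c\eta)^{n/2}$.
\end{proof}

\subsection{Strands and cores}

Let $x\in\Z^3$ and let $r\ge1$ be an integer. Run $W$ until it is in $\bar B(x,3r)$, then until it leaves $B(x,4r)$, and repeat. The segments of the second kind are the \emph{strands} of $(x,r)$. The same procedure with radii $r$ and $2r$ defines the \emph{cores}. Each core is part of a strand.

Let $\mathcal G_{x,r}$ be generated by the segments before, between and after the cores, each parametrized from time zero. Given $\mathcal G_{x,r}$, the cores are independent Brownian motions conditioned on their exit points from $B(x,2r)$.

Throughout, $\LL$ is a translate of $\Z^3$, and all constants are uniform in $\LL$. For $\Gamma\subset\R^3$, let $\|\Gamma\|$ be the number of $v\in\LL$ such that $B(v,1)$ meets $\Gamma$. Given $\eps>0$ and an integer $N$, put $\Delta_r=N^\eps r^\gamma$. Let $\mathcal E_N$ be the event that the following hold for all $x\in\Z^3\cap B(3N)$ and all integers $1\le r\le N$.
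\begin{itemize}
\item[(E1)] There are at most $\log^2N$ strands of $(x,r)$, and their durations lie between $r^2/\log^2N$ and $r^2\log^2N$.
\item[(E2)] Any two points of a strand are joined within that strand by a curve $\Gamma$ with $\|\Gamma\|\le\Delta_r$.
\end{itemize}

\begin{lemma}\label{lem:regular}
For large $N$, we have $\Pp(\mathcal E_N^c)\le e^{-c\log^2N}$.
\end{lemma}
\begin{proof}
It suffices to treat one pair $(x,r)$. Each strand is followed by another with conditional probability $3/4$. It begins at a stopping time and must travel a distance between $r$ and $7r$. This gives (E1).

Cut the path following the start of a strand into $n=\lceil r^2\log^2N\rceil$ unit time cells. Outside an event of probability $e^{-c\log^2N}$, each has diameter at most $\log N$, and by (S1) their variable $Y_n$ is at most $N^{\eps/2}r^\gamma$. Two points of the strand are then joined within it through at most $Y_n+2$ complete or partial cells. Each cell meets at most $C\log^3N$ of the unit balls.
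\end{proof}

\subsection{Near-intersections}

Let $J_{x,r}$ be the number of $v\in\LL\cap B(x,r/2)$ such that $\bar B(v,2)$ meets two disjoint cores of $(x,r)$.

\begin{lemma}\label{lem:near}
There are absolute constants $\zeta\in(0,1]$ and $C$ such that, if $m$ denotes the number of cores,
\[
 \E[J_{x,r}\mid\mathcal G_{x,r}]\le Cm^2r^{-\zeta},\qquad
 \E J_{x,r}\le Cr^{-\zeta}\min\{1,r/|x|\}.
\]
\end{lemma}
\begin{proof}
We may assume that $r$ is large. Split the cores into successive passages from $\bar B(x,r)$ to $\partial B(x,3r/2)$. By Harnack's inequality, the expected number of passages in a core is bounded, and the conditional law of each passage has bounded density with respect to that of Brownian motion. For the first bound it thus suffices to consider two independent Brownian motions $X^1,X^2$, started in $\bar B(x,r)$ and stopped on leaving $B(x,3r/2)$.

Call $\bar B(v,2)$, $v\in\LL\cap B(x,r/2)$, \emph{marked} if $X^1$ visits it. Let $\chi$ be the exponent of Lemma~\ref{lem:hit} for $\lambda=10$, and put $b=\chi/10$. Apply that lemma at each $v$ with $\rho=2$, once with $(\rho',\lambda)=(r/2,10)$ and once with $(\rho',\lambda)=(r^b,10/b)$. The exceptional event has probability at most $Cr^{-7}$ and contributes at most $Cr^{-4}$. Outside it, a Brownian motion started in a marked ball $\bar B(v,2)$ misses $X^1$ until leaving $B(v,r^b)$ with probability at most $1/2$. It misses $X^1$ until leaving $B(v,r/2)$ with probability at most $Cr^{-\chi}$.

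Fix such a path $X^1$. Let $t_1$ be the first time at which $X^2$ is in a marked ball. Let $t_{j+1}$ be the first such time after $X^2$ has moved distance $2r^b$ from $X^2_{t_j}$. At most $Cr^{3b}$ marked balls are visited during $[t_j,t_{j+1})$. The probability that $t_j$ occurs before $X^2$ is stopped and that the two paths are disjoint is at most $2^{-(j-1)}Cr^{-\chi}$. Summing over $j$ gives the first bound with $\zeta=\chi/2$.

The second follows because $\Pp(m>j)\le2^{-j}\min\{1,r/|x|\}$ for $j\ge0$.
\end{proof}

\section{The upper bound for the random walk}\label{sec:upper}

We adapt the comparison of two time meshes from \cite[Section 2]{S}. Let $Y_m^{(k)}$ be defined like $Y_m$, with the blocks $S([ik,(i+1)k])$, $0\le i<m$, as cells.

\begin{lemma}\label{lem:transfer}
For fixed $m$, there are couplings under which $\Pp(Y_m^{(k)}\le Y_m)\to1$ as $k\to\infty$.
\end{lemma}
\begin{proof}
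Rescale the walk in space by $\sqrt{3/k}$ and in time by $1/k$, and couple it so that it converges to $W$ uniformly on $[0,m]$. It suffices to show, for $i+2\le j<m$, that with probability tending to one blocks $i$ and $j$ meet whenever the Brownian cells $i$ and $j$ do.

Points are polar for $W$. Hence, given $\beta>0$, there are $b,L>0$ such that the following holds with probability at least $1-\beta$: the path $W([0,m])$ lies in $B(L)$, and the terminal point of each of the two cells is at distance at least $10b$ from the other cell.

Let $\rho$ be small. Call $x\in\rho\Z^3\cap B(2L)$ \emph{marked} if block $i$ visits $\bar B(x,2\rho)$, and a walk started anywhere in this ball misses block $i$ until leaving $B(x,b)$ with probability at most $C\rho^\chi$. Here $\chi$ is given by Lemma~\ref{lem:hit} with $\lambda=4$, and $C$ depends on $b$. By that lemma and a union bound, outside an event of probability $O(\rho)$, a point $x$ is marked whenever block $i$ visits $\bar B(x,2\rho)$ and ends outside $B(x,b)$.

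Suppose that the Brownian cells meet and these events occur. For large $k$, block $j$ then visits $\bar B(x,2\rho)$ for a marked $x$. Its first visit to such a ball is a stopping time, and it leaves the corresponding $B(x,b)$ before it ends. So it misses block $i$ with probability at most $C\rho^\chi$. Let $k\to\infty$, then $\rho\downarrow0$, then $\beta\downarrow0$.
\end{proof}

Write $\mathcal R[u,v]$ for the trace of the walk between times $u$ and $v$, and set
\[
 Z_{a,b}=\max_{a\le u\le v\le b}d_{\mathcal R[u,v]}(S_u,S_v),\qquad Z_n=Z_{0,n}.
\]

\begin{proposition}\label{prop:upper}
We have $\E Z_n^p\le n^{p\theta+o(1)}$ for all $p>0$, and $Z_n\le n^{\theta+o(1)}$ almost surely.
\end{proposition}
\begin{proof}
Note that $Z_{a,c}\le Z_{a,b}+Z_{b,c}$ and $Z_{a,a+1}=1$. Put $z_n=\E Z_n$ and $t_0=0$, and let $t_{j+1}$ be the first $t$ with $Z_{t_j,t}\ge2z_n$. Markov's inequality and the strong Markov property give $\Pp(t_j\le n)\le2^{-j}$. On $\{t_j>n\}$ we have $Z_n<j(2z_n+1)$. Therefore
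\begin{equation}\label{eq:tail}
 \Pp(Z_n\ge3jz_n)\le2^{-j}.
\end{equation}
A subinterval of $[0,km]$ consists of consecutive complete blocks and at most two partial ones. Following a shortest path in the intersection graph of the complete blocks gives
\[
 Z_{km}\le\bigl(Y_m^{(k)}+2\bigr)\max_{i<m}Z_{ik,(i+1)k}.
\]
By \eqref{eq:tail}, the maximum has $L^2$ norm at most $Cz_k\log(m+1)$. By Lemma~\ref{lem:transfer}, (S1) and $Y_m^{(k)}\le m$, the first factor has $L^2$ norm at most $C\,\E Y_m$ for $k\ge k_0(m)$. Thus $z_{km}\le C\log(m+1)\,\E Y_m\,z_k$ for these $k$, with $C$ absolute. Iteration and monotonicity yield
\[
 \limsup_{n\to\infty}\frac{\log z_n}{\log n}\le\frac{\log(C\log(m+1)\,\E Y_m)}{\log m}.
\]
The right side tends to $\theta$ as $m\to\infty$. Both claims now follow from \eqref{eq:tail}.
\end{proof}

\section{Distances with jumps}\label{sec:routes}

We now define the distances to be compared. Fix $0<\delta<1/10$, take $\zeta$ from Lemma~\ref{lem:near}, and set
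\begin{equation}\label{eq:param}
 \kappa=\delta\zeta/40,\qquad\eps=\kappa/10,\qquad\alpha=\theta-\eps/4,\qquad\tau=N^\delta .
\end{equation}
These values are used in $\mathcal H(s,a)$ and $\mathcal E_N$. Until the end of Section~\ref{sec:compare}, constants and the threshold for $N$ to be large depend only on $\delta$.

A \emph{route} consists of curves $\omega_0,\dots,\omega_k$ in $K$, possibly constant, and sites $v_1,\dots,v_k\in\LL$, such that the end of $\omega_{i-1}$ and the start of $\omega_i$ both lie in $\bar B(v_i,2)$. We say that it \emph{jumps} at $v_i$. Its points are those of the curves, in their natural order, and a \emph{subroute} is the portion between two of them. Its \emph{cost} is
\[
 k\tau+\|\omega_0\cup\dots\cup\omega_k\|.
\]
Its \emph{$R$-cost} is defined in the same way, counting only unit balls centred in $B(2R)$.

For $1\le R\le N$ and $\Lambda\subset\LL_R:=\LL\cap B(R)$, a \emph{$\Lambda$-route} is one that jumps only at sites of $\Lambda$. Let $d_\Lambda(y,z)$ be the least $R$-cost of a $\Lambda$-route from $y$ to $z$. The minimum is attained, and $d_\Lambda$ satisfies the triangle inequality. Write $d=d_\varnothing$ and $d_*=d_{\LL_R}$, so that $d_*\le d$.

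\begin{theorem}\label{thm:compare}
For all large $N$ and all $1\le R\le N$, the following statement holds.
\begin{itemize}
\item[$\mathsf P(R)$:] For each $\LL$, with probability at least $1-N^{-\kappa}$,
\begin{equation}\label{eq:compare}
 d(y,z)\le d_*(y,z)+N^{-\kappa}R^\gamma\qquad\text{for all }y,z\in K\cap B(R/2).
\end{equation}
\end{itemize}
\end{theorem}

The proof occupies the next two sections. It uses the following bounds on $d$.

\begin{lemma}\label{lem:basic}
On $\mathcal E_N$, we have $d(y,z)\le N^{2\eps}R^\gamma$ for all $y,z\in K$. If also $\mathcal H(s,a)$ occurs with $s\le R$, then
\begin{equation}\label{eq:lower}
 d(y,z)\ge as^{2\alpha}/\log^4N\qquad(y\in K\cap\bar B(2as),\ z\in K\setminus B(s/4)).
\end{equation}
\end{lemma}
\begin{proof}
Follow $W$ between visits to $y$ and $z$, and replace its portion in each strand of $(0,\lceil R\rceil)$ by a curve from (E2). The remainder avoids $B(3R)$ and has no $R$-cost. This proves the first bound.

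Let $f$ be as in $\mathcal H(s,a)$. By (E1) with $r=1$, a unit ball centred in $B(2R)$ is visited only during at most $\log^2N$ time intervals, each of length at most $\log^2N$. The values of $f$ on that ball therefore form a set of measure at most $a^{-1}s^{-2\alpha}\log^4N$. On a curve from $y$ to $z$, stopped at $\partial B(s/4)$, the function $f$ takes every value in $[0,1]$. The balls $B(v,1)$ cover this curve, which gives \eqref{eq:lower}.
\end{proof}

\section{Resampling the cores}\label{sec:resample}

In this section we show that the cores can connect the surrounding parts of the path in such a way that every use of the connection is expensive.

\subsection{Gates}

Let $e_1,e_2$ be the first two coordinate vectors. The basic building block is a Brownian segment that is costly to cross and leaves room for the path that leads to it.

\begin{lemma}\label{lem:gate}
There are $a\in(0,1/20)$ and $w\in(0,a/4)$ such that the following holds for large $N$. Suppose that $100\le s\le N$ and that $\mathsf P(s)$ holds. Let $K'$ be the range of Brownian motion from any point $z'$, stopped on leaving $B(z',s)$. With probability at least $1/2$:
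\begin{itemize}
\item[\textup{(G1)}] $K'$ is at distance at least $4ws$ from $\{z'-te_1:t\ge as\}$;
\item[\textup{(G2)}] every route in $K'\cap B(z',s/3)$ from $\bar B(z',2as)$ to the complement of $B(z',s/4)$ has cost at least $N^{-\eps}s^\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Translate $z'$ to the origin, shifting $\LL$ with it. Choose $a$ with $\Pp(\mathcal H(s,a))\ge7/8$. A half-line is polar, so by scaling we can choose $w$ such that (G1) has probability at least $7/8$. Suppose that $\mathcal E_N$, $\mathcal H(s,a)$ and \eqref{eq:compare} with $R=s$ hold for the unstopped path. Then a route as in (G2) costs at least
\[
 as^{\gamma-\eps/2}/\log^4N-N^{-\kappa}s^\gamma\ge N^{-\eps}s^\gamma.\qedhere
\]
\end{proof}

\subsection{Joining the clusters}

Suppose that $|x|>4r$. Removing the cores from the strands of $(x,r)$ leaves segments that we call \emph{pieces}. Each starts at distance $2r$ or $3r$ from $x$ and ends on first reaching distance $r$ or $4r$. Declare two pieces related if they intersect or belong to the same strand. A \emph{cluster} is the union of a class of the equivalence relation so generated. Distinct clusters are disjoint compact sets. A cluster is \emph{active} if it meets $\bar B(x,2r)$. The two ends of a core lie on the same active cluster.

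Let $\mathcal B_{x,r}$ be the event that both of the following hold.
\begin{itemize}
\item[(B1)] Some core meets every active cluster.
\item[(B2)] Every route from one active cluster to another, whose remaining points lie on cores, has a subroute in $B(x,r/2)$ of cost at least $N^{-2\eps}r^\gamma$.
\end{itemize}

Let $\mathfrak S$ be the ordered list of pieces, translated and scaled so that $x=0$ and $r=1$. It is $\mathcal G_{x,r}$-measurable, and it determines the clusters and the ends of the cores. We call such a list \emph{generic} if its pieces have zero two-dimensional Hausdorff measure, all their nondegenerate subpaths are nonpolar, and every piece that meets $\bar B(2)$ meets $B(2)$. Brownian pieces have these properties almost surely; see \cite[Chapters 4 and 8]{MP}.

\begin{proposition}\label{prop:join}
Fix $M\ge1$. There is a measurable function $q(\mathfrak S)>0$ of generic lists having at most $M$ pieces and at least one core, independent of $N$, $x$ and $r$, with the following property for $N\ge N_0(\delta,M)$. If $1/q\le r\le N$ and $\mathsf P(r/(100M))$ holds, then every inactive cluster avoids $\bar B(x,2r+4)$, and
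\[
 \Pp(\mathcal B_{x,r}\mid\mathcal G_{x,r})\ge q.
\]
\end{proposition}
\begin{proof}
We work in the rescaled picture, in which jumps have length at most $4/r$. Inactive clusters are at positive distance from $\bar B(2)$, so the first assertion holds for small $q$. We also require $q\le10^{-4}/M$.

Let $H_1,\dots,H_n$ be the active clusters, indexed modulo $n$, with the first core attached to $H_1$. If $n=1$, then $\mathcal B_{x,r}$ is certain. Assume $n\ge2$.

\emph{Step 1: disjoint regions.} Put $s=1/(100M)$ and $z_i=10is\,e_2$ for $1\le i\le n$. The balls $\bar B(z_i,2s)$ are disjoint and lie in $B(1/4)$. Define the disjoint compact connected sets
\begin{align*}
 \sigma_i&=\{z_i-te_1:0\le t\le2s\},\\
 \Sigma_i&=\{y:s/2\le|y-z_i|\le3s/2,\ \operatorname{dist}(y,\sigma_i)\ge3ws\}\cup\{z_i+te_1:s\le t\le2s\}.
\end{align*}
We choose compact connected sets $F_i\subset\bar B(2)$ such that:
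\begin{itemize}
\item $F_i$ contains $\sigma_i$, $\Sigma_{i-1}$, the ends of all cores attached to $H_i$, and a point of $H_i\cap B(2)$;
\item $F_i$ meets the open balls $B(z_j,2s)$ only in $\sigma_i\cup\Sigma_{i-1}$;
\item the sets $F_i\cup H_i$ are pairwise disjoint.
\end{itemize}
To do so, let $D=B(2)\setminus\bigcup_j\bar B(z_j,2s)$. Attach short radial segments, leading into $D$, to the exit points of the cores and to the points $z_j\pm2se_1$. For $i=1,\dots,n$ in turn, join the required points by polygonal arcs in $D$ that avoid the other clusters and the segments and arcs assigned to them. This is possible because a closed set of zero two-dimensional measure cannot disconnect a domain in $\R^3$.

Let $O_i$ be the intersection of $B(2)$ with an open neighbourhood of $F_i$ of width less than $ws$. We take the width so small that the sets $\bar O_i\cup H_i$ are still disjoint. Each $O_i$ is connected.

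\emph{Step 2: the prescribed behaviour.} We ask each core other than the first to stay in the region $O_i$ of its cluster until it exits. We ask the first core to do the following for $i=1,\dots,n$ in turn.
\begin{itemize}
\item Staying in $O_i$, it hits $H_i$ and then reaches $\bar B(z_i,ws)$, at a point $z_i'$.
\item It then runs until it leaves $B(z_i',s)$, and the range $K_i'$ of this segment satisfies the rescaled (G1) and (G2).
\end{itemize}
By (G1), the latter segment ends in $\Sigma_i\subset O_{i+1}$. After the $n$-th round, the first core is to stay in $O_1$ until it exits.

Each of these finitely many stages has conditional probability bounded below in terms of $\mathfrak S$ alone. Indeed, a stage of the first kind starts in a fixed compact subset of the connected open set $O_i$. It can be carried out in a relatively compact subdomain, which contains a nonpolar part of $H_i$. A stage of the second kind has probability at least $1/2$ for Brownian motion, by Lemma~\ref{lem:gate}. In both cases Harnack's inequality shows that conditioning on the exit point changes the probability by a bounded factor. For the stages that end a core, $O_i$ contains a relative neighbourhood of the exit point. The conditioned motion can reach a point near the exit point within $O_i$, and then remain in that neighbourhood, with positive probability.

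All geometric choices can be made from countable families, so the resulting lower bound $q$ can be taken measurable.

\emph{Step 3: verification.} Property (B1) is clear. For (B2), set
\begin{align*}
 V_i&=H_i\cup\bar O_i\cup\bigl(K_i'\cap\bar B(z_i',2as)\bigr)\cup\bigl(K_{i-1}'\setminus B(z_{i-1}',s/4)\bigr),\\
 Q_i&=\{y\in K_i':2as\le|y-z_i'|\le s/4\}.
\end{align*}
These sets cover the cores and the active clusters. By (G1), the points of $K_i'$ outside $B(z_i',2as)$ are at distance at least $2ws$ from the neighbourhood of $\sigma_i$ used in $O_i$. It follows that there is $c(\mathfrak S)>0$ such that distinct $V_i$ are at distance at least $c(\mathfrak S)$, and $Q_i$ is at distance at least $c(\mathfrak S)$ from $K\setminus K_i'$ and from all the $\bar O_j$. Decrease $q$ so that $4/r<c(\mathfrak S)$.

Consider a route as in (B2), starting on $H_i$. Take its first point in $\bigcup_{j\ne i}V_j$ and its last earlier point in $V_i$. Between them it lies in a single $Q_l$, so both points belong to $K_l'$. Since they are in different sets $V_j$, one is in $\bar B(z_l',2as)$ and the other is outside $B(z_l',s/4)$. By (G2), this subroute costs at least $N^{-\eps}(r/(100M))^\gamma\ge N^{-2\eps}r^\gamma$.
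\end{proof}

\subsection{Existence of a good radius}

Set $q=0$ for nongeneric lists, and $q=1$ for generic lists without a core. Given $M$ and $\eta>0$, call $(x,r)$ \emph{good} if $|x|>4r$, there are at most $M$ pieces, and $q(\mathfrak S)\ge\eta$. This event belongs to $\mathcal G_{x,r}$.

\begin{lemma}\label{lem:good}
There are $M$ and $\eta$, depending only on $\delta$, such that the following holds for large $N$. Let $r_0\ge1$ be an integer and $|x|>r_0N^\eps$. With probability at least $1-N^{-50}$, the pair $(x,r_k)$ is good for one of the radii
\begin{equation}\label{eq:radii}
 r_k=16^kr_0,\qquad 0\le k<n:=\lfloor\eps\log_{16}N\rfloor .
\end{equation}
\end{lemma}
\begin{proof}
Pieces for different radii lie in disjoint annuli. List all of them chronologically, and let $L$ be their number. The function $y\mapsto|y-x|^{-1/2}$ is strictly superharmonic away from $x$. By scaling, its conditional expectation decreases by a factor at most $1-c$ along each piece, and it does not increase between pieces. Its value at the start of any piece exceeds its value at the origin. Hence $\Pp(L>j)\le(1-c)^j$. Choose $M$ such that $\Pp(L>Mn/2)\le N^{-51}$.

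The \emph{itinerary} records the spheres on which the successive pieces start and end. There are at most $4^L$ itineraries of length $L$. Each piece starts at the first hit of its initial sphere after the preceding piece has ended, or after time zero for the first piece. The distance from $x$ changes by a factor at least $4/3$ before this hit. The hitting distribution therefore has density at most an absolute constant $C_0\ge1$ with respect to the uniform law.

Consequently, for a given itinerary of length $L$, the law of the pieces is at most $C_0^L$ times a product law. Under the product law they are independent Brownian motions, started uniformly on their spheres and stopped on leaving their annuli.

For a single radius there are finitely many itineraries with at most $M$ pieces. The product probability of following one of them with $q<\eta$ is at most some $\psi(\eta)$, independent of the radius, and $\psi(\eta)\to0$ as $\eta\downarrow0$. If $L\le Mn/2$, then at least $n/2$ radii have at most $M$ pieces. The probability that no radius is good is thus at most
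\[
 N^{-51}+(8C_0)^{Mn/2}\psi(\eta)^{n/2},
\]
which is at most $N^{-50}$ for small $\eta$.
\end{proof}

\subsection{The effect on distances}

We keep these values of $M$ and $\eta$. Fix $R$ and $\Lambda\subset\LL_R$. For $v\in\LL_R$, define the \emph{gain}
\[
 g_v(y,z)=d_{\Lambda\setminus\{v\}}(y,z)-d_{\Lambda\cup\{v\}}(y,z)\ge0.
\]
Suppose that $(x,r)$ is good and has a core, with $x\in B(3N)$ and $1/\eta\le r\le N$. Let $K^\circ$ be the union of the segments before, between and after the cores. It contains the clusters and avoids $B(x,r)$.

For $y,z\in K\setminus\bar B(x,3r)$, consider $\Lambda$-routes in $K^\circ$ from $y$ to $z$ that may also make certain moves free of charge.
\begin{itemize}
\item Let $d^+$ be the least $R$-cost when free moves are allowed between any two points of the same active cluster.
\item Let $d^-$ be the least $R$-cost when one free move is allowed, between any two points of the union $H$ of the active clusters.
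\end{itemize}
Both are determined by $\Lambda$ and $\mathcal G_{x,r}$. Neither depends on the sites of $\Lambda$ in $B(x,r/2)$. Let $\mathcal O_{x,r}(y,z)$ be the event that all the conditions above hold and $d^+-d^->M\Delta_r$.

\begin{lemma}\label{lem:effect}
In this setting, the following hold on $\mathcal E_N$.

\textup{(i)} If $v\in\LL_R\cap B(x,r/2)$, $g_v(y,z)>0$ and $g_v(y,z)+\tau>2M\Delta_r$, then $\mathcal O_{x,r}(y,z)$ occurs.

\textup{(ii)} On $\mathcal O_{x,r}(y,z)\cap\mathcal B_{x,r}$, every minimizing $\Lambda$-route from $y$ to $z$ has a subroute in $B(x,r/2)$ of cost at least $N^{-2\eps}r^\gamma$.
\end{lemma}
\begin{proof}
Inactive clusters avoid $\bar B(x,2r+4)$. Thus $K\setminus H$ splits into an inner part, contained in the cores, and an outer part, contained in $K^\circ\setminus\bar B(x,2r+4)$. A portion of a route that avoids $H$ lies entirely in one of these parts.

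(i) A route for $d^+$ can be shortened so that it makes at most one free move in each cluster. Replace these moves by curves through the corresponding strands, of which there are at most $M$. By (E2),
$d_{\Lambda\setminus\{v\}}\le d^++M\Delta_r$.

Since $g_v>0$, a minimizing $(\Lambda\cup\{v\})$-route jumps at $v$. It visits $H$ both before and after this jump. Replacing the portion between its first and last visits to $H$ by a free move gives $d^-\le d_{\Lambda\cup\{v\}}-\tau$. Hence $d^+-d^-\ge g_v+\tau-M\Delta_r>M\Delta_r$.

(ii) By (B1), the strands of the active clusters have connected union. Therefore $d_\Lambda\le d^-+M\Delta_r<d^+$.

Now take a $\Lambda$-route from $y$ to $z$ without a subroute of the stated kind. At its first visit to an active cluster, make a free move to its last visit to that cluster. By (B2), the portion from there to the next visit to $H$, if any, cannot lie in the inner part, so it lies in $K^\circ$. Repeating this step produces a route admissible for $d^+$, at no greater $R$-cost. The original route has $R$-cost at least $d^+$ and is not minimizing.
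\end{proof}

\section{Proof of the comparison theorem}\label{sec:compare}

We prove Theorem~\ref{thm:compare} by induction on the scale, with $N$ fixed. If $N^{2\eps}R^\gamma\le\tau$, then Lemma~\ref{lem:basic} gives $d_*=d$ on $\mathcal E_N$, and $\mathsf P(R)$ follows. We may thus assume that $N^{2\eps}R^\gamma>\tau$, so that $R\ge N^{\delta/2}$, and that $\mathsf P(R')$ holds for $1\le R'\le R/2$.

Let $\nu$ be the occupation measure of $W$ restricted to $B(R)$, and put
\[
 \Phi(\Lambda)=\iint d_\Lambda(y,z)\,\nu(dy)\,\nu(dz).
\]
On $\mathcal E_N$, property (E1) and Lemma~\ref{lem:basic} give
\begin{equation}\label{eq:mass}
 \nu(\bar B(x,3r))\le r^2\log^4N,\qquad\nu(\R^3)\le4R^2\log^4N,\qquad\Phi(\Lambda)\le N^{3\eps}R^{4+\gamma}.
\end{equation}

\subsection{The derivative}

Let $\Lambda_p$ contain each site of $\LL_R$ independently with probability $p$, independently of $W$. Put $\phi(p)=\E\Phi(\Lambda_p)$.

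\begin{proposition}\label{prop:derivative}
For $0<p<1$, we have $-\phi'(p)\le N^{-18\kappa}R^{4+\gamma}$.
\end{proposition}
\begin{proof}
By Russo's formula, with $\Lambda=\Lambda_p$,
\begin{equation}\label{eq:russo}
 -\phi'(p)=\E\iint\sum_{v\in\LL_R}g_v(y,z)\,\nu(dy)\,\nu(dz).
\end{equation}
We always have $g_v\le CR^3$, and $\E\,\nu(\R^3)^4\le CR^8$. By the Cauchy--Schwarz inequality, an event of probability at most $N^{-40}$ contributes at most $CN^{-10}$ to \eqref{eq:russo}.

\emph{Step 1: choice of scales.} Let $G$ range over the numbers $2^j\tau\le N^{2\eps}R^\gamma$, $j\ge0$. For each $G$, put
\[
 r_0=\lceil(GN^{-6\eps})^{1/\gamma}\rceil .
\]
Let $r$ range over the radii \eqref{eq:radii}, and $x$ over $\lfloor r_0/4\rfloor\Z^3\cap B(R+r_0)$. Since $1<\gamma\le5/3$,
\begin{equation}\label{eq:scales}
 GN^{-6\eps}\le r^\gamma\le GN^{-4\eps},\qquad N^{\delta/2}\le r\le RN^{-\eps},\qquad\Delta_r\le GN^{-3\eps}.
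\end{equation}
In particular, $r^{-\zeta}\le N^{-20\kappa}$, and the induction hypothesis allows us to apply Proposition~\ref{prop:join} at every good pair $(x,r)$ with a core.

By Lemmas~\ref{lem:regular} and~\ref{lem:good}, we may restrict \eqref{eq:russo} to the event that $\mathcal E_N$ occurs and that, for each $G$, every centre with $|x|>r_0N^\eps$ has a good radius.

Suppose that $g_v(y,z)>0$. A minimizing $(\Lambda\cup\{v\})$-route jumps at $v$ exactly once, say from $y'$ to $z'$. Replacing this jump by a curve shows that
\[
 g_v(y,z)+\tau\le d(y',z')\le N^{2\eps}R^\gamma .
\]
Choose $G$ with $G\le g_v+\tau<2G$, and a centre $x$ with $|x-v|<r_0/2$. For each radius $r$, the points $y'$ and $z'$ lie on cores of $(x,r)$. These cores are disjoint, since otherwise (E2) would give $d(y',z')\le2\Delta_r<G$. So $v$ is counted by $J_{x,r}$. If $(x,r)$ is good and $y,z\notin\bar B(x,3r)$, then $\mathcal O_{x,r}(y,z)$ occurs by Lemma~\ref{lem:effect}(i). We conclude that
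\begin{equation}\label{eq:split}
\begin{split}
 \sum_vg_v(y,z)\le\sum_G2G\Bigl[&\sum_{|x|\le r_0N^\eps}J_{x,r_0}
 +\sum_r\sum_{|x|>r_0N^\eps}J_{x,r}\one_{\{y\text{ or }z\in\bar B(x,3r)\}}\\
 &+\sum_r\sum_{|x|>r_0N^\eps}J_{x,r}\one_{\mathcal O_{x,r}(y,z)}\Bigr].
\end{split}
\end{equation}
We bound the contribution of each term to \eqref{eq:russo}, for fixed $G$ and $r$.

\emph{Step 2: the first two terms.} The first sum has at most $CN^{3\eps}$ centres. For the second, $\sum_xr/|x|\le C(r/r_0)(R/r_0)^2$. By Lemma~\ref{lem:near}, \eqref{eq:mass} and $r/r_0\le N^\eps$, each contribution is at most
\[
 CG\,N^{3\eps-20\kappa}R^4\log^8N\le N^{6\eps-20\kappa}R^{4+\gamma}.
\]

\emph{Step 3: the last term.} Put
$\Xi_{x,r}=\iint\one_{\mathcal O_{x,r}(y,z)}\,\nu(dy)\,\nu(dz)$.
This variable is determined by $\Lambda$ and $\mathcal G_{x,r}$, because it involves $\nu$ only outside $\bar B(x,3r)$. It vanishes unless $(x,r)$ is good and has a core. Condition on $\Lambda$ and $\mathcal G_{x,r}$. Lemma~\ref{lem:near} and Proposition~\ref{prop:join} then give the key inequality
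\begin{equation}\label{eq:key}
 \E[J_{x,r}\Xi_{x,r}]\le CM^2r^{-\zeta}\,\E\,\Xi_{x,r}
 \le CM^2\eta^{-1}r^{-\zeta}\,\E[\one_{\mathcal B_{x,r}}\Xi_{x,r}].
\end{equation}
We may restrict the last expectation to $\mathcal E_N$, with an error smaller than any power of $1/N$.

On $\mathcal E_N$, fix $y,z$ and a minimizing $\Lambda$-route between them. By Lemma~\ref{lem:effect}(ii), it has a subroute in $B(x,r/2)$ of cost at least $N^{-2\eps}r^\gamma$ whenever $\mathcal B_{x,r}\cap\mathcal O_{x,r}(y,z)$ occurs. All unit balls met by such a subroute are centred in $B(2R)$. Each jump and each unit ball is counted for at most $C(r/r_0)^3\le CN^{3\eps}$ centres. Hence
\[
 \sum_x\one_{\mathcal B_{x,r}}\one_{\mathcal O_{x,r}(y,z)}\le CN^{5\eps}r^{-\gamma}d_\Lambda(y,z).
\]
Integrate this over $y,z$, and use \eqref{eq:key}, \eqref{eq:mass} and \eqref{eq:scales}. The contribution of the last term in \eqref{eq:split} is at most
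\[
 CG\,r^{-\zeta}N^{5\eps}r^{-\gamma}N^{3\eps}R^{4+\gamma}\le CN^{14\eps-20\kappa}R^{4+\gamma}.
\]
There are $O(\log^2N)$ pairs $(G,r)$, and $14\eps<2\kappa$. This proves the proposition.
\end{proof}

\subsection{From the average to all pairs}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Integrating over $p$ gives
\begin{equation}\label{eq:average}
 \E[\Phi(\varnothing)-\Phi(\LL_R)]\le N^{-18\kappa}R^{4+\gamma}.
\end{equation}
Suppose that $\mathcal E_N$ occurs and \eqref{eq:compare} fails for some $y,z$. Put $r=\lceil RN^{-2\kappa}\rceil$. Each of $y,z$ lies on a strand of some pair $(x,r)$ with $x$ within distance one of that point. These strands are contained in $B(R)$ and have $\nu$-mass at least $r^2/\log^2N$. Their $d$-diameters are at most $\Delta_r\le N^{-\kappa}R^\gamma/8$.

By the triangle inequality, $d-d_*\ge N^{-\kappa}R^\gamma/2$ on the product of the two strands. Since $d\ge d_*$ everywhere,
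\[
 \Phi(\varnothing)-\Phi(\LL_R)\ge N^{-10\kappa}R^{4+\gamma}.
\]
By \eqref{eq:average}, this has probability at most $N^{-8\kappa}$. Adding $\Pp(\mathcal E_N^c)$ proves $\mathsf P(R)$ and completes the induction.
\end{proof}

\section{Chains and random walk distances}\label{sec:end}

We first deduce lower bounds for chains in $K$, and then transfer them to the walk.

\begin{proposition}\label{prop:chains}
Fix $0<\delta<1/10$. The following hold almost surely, with $R$ and $h$ ranging over integer powers of two.

\textup{(i)} For each $R$ and all small $h$, every $h$-chain in $K$ from $0$ to the complement of $B(R)$ has at least $(R/h)^{\gamma-2\delta}$ steps.

\textup{(ii)} For all large $R$, every $R^\delta$-chain in $K$ from $0$ to the complement of $B(R)$ has at least $R^{\gamma-4\delta}$ steps.
\end{proposition}
\begin{proof}
Fix $a>0$ and take $\LL=\Z^3$. Suppose that $N$ is large and that the following occur: $\mathcal E_N$, the event \eqref{eq:compare} at scale $N$, and $\mathcal H(s,a)$ for some $s\in[N^{1-\eps},N]$. Take a $1$-chain from $0$, stopped at its first point $z$ outside $B(N/4)$, and let $k$ be its number of steps. Each step is a jump at a site of $\LL_N$, so $d_*(0,z)\le2k\tau$. By \eqref{eq:lower}, $d(0,z)\ge N^{\gamma-3\eps}$. Thus \eqref{eq:compare} gives
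\begin{equation}\label{eq:steps}
 k\ge\frac{N^{\gamma-3\eps}-N^{\gamma-\kappa}}{2N^\delta}\ge N^{\gamma-2\delta}.
\end{equation}

We apply this to the Brownian motion $(h^{-1}W_{h^2t})_{t\ge0}$ with $N=4R/h$. In (i), $R$ is fixed and $h\downarrow0$. In (ii), $R\to\infty$ and $h$ is the power of two in $[R^\delta,2R^\delta)$. In either case, the Borel--Cantelli lemma shows that the first two events eventually occur. The third is the event that $\mathcal H(s,a)$ occurs for $W$ for some $s\in[4RN^{-\eps},4R]$.

In (i), Lemma~\ref{lem:holder} gives $\mathcal H(4R,a)$ for some $a>0$ almost surely. In (ii), fix $a$ with $\Pp(\mathcal H(1,a))>0$. Brownian scaling is ergodic, so by Birkhoff's theorem the integers $i\ge0$ for which $\mathcal H(2^i,a)$ occurs have positive density. For large $R$, one of these scales $2^i$ lies in the required interval. Both assertions now follow from \eqref{eq:steps}.
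\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:further}]
Since $W_1\ne0$ almost surely, Proposition~\ref{prop:chains}(i) gives $\ell(h)\ge h^{-\gamma+o(1)}$. Conversely, take $n=\lceil h^{-2}\log^2(1/h)\rceil$. By L\'evy's modulus of continuity, all cells $W([i/n,(i+1)/n])$, $i<n$, have diameter at most $h$ when $h$ is small. Therefore $\ell(h)\le L_n+1=h^{-\gamma+o(1)}$.

For the walk we use two classical facts. First, $S$ and $W$ can be coupled so that $|S_n-W_{n/3}|=O(\log n)$ almost surely~\cite{Z}. Second, almost surely $|S_n|=n^{1/2+o(1)}$, and the number of sites visited by time $n$ is asymptotically linear in $n$~\cite{DE}. In particular, $T_R=R^{2+o(1)}$.

Let $y$ be a visited site with $|y|$ large. Consider a $|y|^{\delta/2}$-chain of visited sites from $0$ to $y$. Choose a power of two $R\in(|y|/4,|y|/2]$, and stop the chain at its first site outside $B(2R)$. Its sites lie in $B(3R)$, so they are visited before time $R^3$. Replacing each site $S_i$ by $W_{i/3}$ gives an $R^\delta$-chain in $K$ from $0$ to the complement of $B(R)$. By Proposition~\ref{prop:chains}(ii), the original chain has at least $(|y|/4)^{\gamma-4\delta}$ steps.

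As $\delta$ is arbitrary, this proves $d_{\mathcal R_\infty}(0,y)\ge|y|^{\gamma-o(1)}$ and the lower bounds in \eqref{eq:as}. It also proves the lower bounds for the graphs in Theorem~\ref{thm:further}(ii). The almost sure upper bounds follow from Proposition~\ref{prop:upper}, since
\[
 d_{\mathcal R_\infty}(0,S_n)\le A_n\le U_n\le Z_n,\qquad D_R\le Z_{T_R},
\]
and adding edges cannot increase distances.

The almost sure lower bounds imply the lower bounds on moments. The upper bounds follow from Proposition~\ref{prop:upper}. For $D_R$ we also use $D_R\le T_R$ and $\Pp(T_R>tR^2)\le Ce^{-ct}$.

Finally, fix $\beta>0$. For large $k$, the ball of radius $k$ in $\mathcal R_\infty$ contains all sites visited by time $k^{1/\theta-\beta}$, and only sites visited by time $k^{1/\theta+\beta}$. This gives its volume exponent.
\end{proof}

\section{Further questions}\label{sec:questions}

Our results identify exponents only. The toll $N^\delta$ and the factors $N^\eps$ in the proof leave no control of the subpolynomial corrections, and we have not been able to settle the natural stronger statement.

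\begin{question}
Does $n^{-\theta}A_n$ converge in distribution to a nondegenerate limit? Do the rescaled graph distances converge to a constant multiple of one of the Brownian distances constructed in \cite[Section 4]{S}?
\end{question}

Theorem~\ref{thm:compare} holds for all pairs of points, but its error is additive. It therefore does not decide whether those limiting distances separate all points of the Brownian range \cite[Question 8.3]{S}.

The planar part of \cite[Question 8.1]{S} is also not covered. Proposition~\ref{prop:join} relies on the fact that Brownian pieces do not disconnect space, which fails in two dimensions.

\begin{thebibliography}{99}
\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \emph{J. Stat. Phys.} 63 (1991).
\bibitem{BH} J. B\"aumler and T. Hutchcroft, On self-similar random quotients of the line, arXiv:2610.39953.
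\bibitem{BK} J. van den Berg and H. Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{BL} K. Burdzy and G. F. Lawler, Rigorous exponent inequalities for random walks, \emph{J. Phys. A} 23 (1990), L23--L28.
\bibitem{DE} A. Dvoretzky and P. Erd\H{o}s, Some problems on random walk in space, \emph{Proc. Second Berkeley Symposium} (1951).
\bibitem{GM} E. Gwynne and J. Miller, Local metrics of the Gaussian free field, \emph{Ann. Inst. Fourier} 70 (2020).
\bibitem{HLPS} S. Hern\'andez-Torres, X. Li, E. B. Procaccia and D. Shiraishi, Rotational invariance of chemical distance in low-intensity random interlacements, arXiv:2612.01051.
\bibitem{L96} G. F. Lawler, Cut times for simple random walk, \emph{Electron. J. Probab.} 1 (1996), no. 13.
\bibitem{L99} G. F. Lawler, Loop-erased random walk, in \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
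\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{MP} P. M\"orters and Y. Peres, \emph{Brownian Motion}, Cambridge University Press, 2010.
\bibitem{SLD} Q. Shi, X. Li and Y. Deng, Fractal dimensions of paths on three-dimensional random-walk traces, arXiv:2610.39612.
\bibitem{S} D. Shiraishi, Graph distance and percolation dimension of three-dimensional Brownian motion, arXiv:2610.32137.
\bibitem{Z} A. Yu. Zaitsev, Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, \emph{ESAIM Probab. Stat.} 2 (1998).
\end{thebibliography}
\end{document}
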